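# Asymptotic stability of solitary water waves and of their trains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small gravity solitary waves, and well-ordered trains of them, are nonlinearly orbitally and asymptotically stable for the two-dimensional Euler equations with a free surface, a flat bottom and no surface tension. The perturbation is measured in the energy norm. It needs no spatial weight and may carry small square-integrable vorticity. Global regularity is not known for these equations, so the results are conditional. They hold as long as a Hölder norm, arbitrarily close to the scale-invariant one, stays below a negative power of the size of the perturbation. We also obtain a Liouville property. The proof combines a monotonicity formula for a relative energy with the linear estimate of Pego and Sun, applied in a negative Sobolev space.

## 1. Introduction

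We consider the water wave problem over a flat bottom. With depth and gravity scaled to one, the fluid fills $\Omega(t)=\{-1<y<\eta(t,x)\}$, its free surface is $\Gamma(t)=\{y=\eta\}$, and
$$
\begin{cases}
u_t+u\cdot\nabla u+\nabla p+\mathbf e_2=0,\quad \operatorname{div}u=0&\text{in }\Omega(t),\\
p=0,\quad \eta_t=u\cdot\mathbf n&\text{on }\Gamma(t),\\
u_2=0&\text{on }y=-1 .
\end{cases}\tag{1.1}
$$
Here $\mathbf n=(-\eta_x,1)$. The vorticity $\omega=\operatorname{curl}u=\partial_xu_2-\partial_yu_1$ is transported by the flow.

The Korteweg–de Vries (KdV) and Camassa–Holm (CH) equations approximate (1.1) in shallow water over long but finite times [23, 7]. For CH, Chen, Lan, Liu and Wang [6] recently proved a Liouville theorem and the asymptotic stability of smooth solitons and of soliton trains. Such results give no information on (1.1) as $t\to\infty$, because the approximation expires. Our purpose is to prove the three corresponding statements for (1.1) itself.

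### 1.1. Solitary water waves

Linear waves of (1.1) have speed at most $1$. For each speed
$$c=(1-\epsilon^2)^{-1/2},\qquad 0<\epsilon\ll1,$$
there is an irrotational solitary wave $\eta=\eta_c(x-ct)$, $u=U_c(x-ct,y)$, with $\eta_c\approx\epsilon^2\operatorname{sech}^2(\sqrt3\,\epsilon x/2)$ [2, 21].

To compare flows in different domains we extend $U_c$ above the surface. Write $U_c=(\partial_y\psi_c,-\partial_x\psi_c)$ with $\psi_c=0$ on the bottom. For $y>\eta_c(x)$, replace $\psi_c$ by its Taylor polynomial of degree six in $y$ at $y=\eta_c(x)$.

### 1.2. Nonlinear stability of solitary waves

For KdV, orbital stability goes back to Benjamin [3]. Asymptotic stability was proved by Pego and Weinstein [22] in exponentially weighted spaces and by Martel and Merle [15] in the energy space. Trains were treated in [16]. For smooth CH solitons, orbital stability is due to Constantin and Strauss [8], and asymptotic stability, under a sign condition on the momentum, to [6]. These proofs use that the soliton minimizes one conserved quantity when another is fixed. For the Degasperis–Procesi equation, linear decay in weighted spaces is studied in [10].

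Gravity solitary waves are not constrained minimizers: the Hessian of the energy–momentum functional is indefinite on infinite-dimensional subspaces. Strong surface tension restores the variational structure, and in that case Mielke [17] and Buffoni [4] proved orbital stability, conditional on an a priori bound for the solution.

Without surface tension, the closest result is that of Pego and Sun [21]. They proved that the equations *linearized* at a small solitary wave decay in an exponentially weighted norm. For the Fermi–Pasta–Ulam lattice and the Benney–Luke equation, which also lack a variational structure, linear estimates of this kind have been turned into nonlinear stability [11, 18, 19]. To our knowledge, no nonlinear stability theorem, conditional or not, has been proved for gravity solitary waves.

### 1.3. Main results

**Definition 1.** A solution of (1.1) is *regular* on a time interval if $\inf_x\eta(t,x)>-1$ and, after straightening the domain, $\eta$, $u$ and $p+y$ are $C^1$ in time with values in $H^5$.

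The local theory provides such solutions [14, 5]. No bound on their $H^5$ norms is used. Fix $0<\alpha<\frac12$ and set
$$\mathcal B(t)=\|\eta(t)\|_{C^{1,\alpha}(\mathbb R)}+\|u(t)\|_{C^{1/2+\alpha}(\overline{\Omega(t)})}.$$
Given speeds $\mathbf c=(c_j)_{j=1}^N$ and positions $\mathbf x=(x_j)_{j=1}^N$, put
$$\bar\eta=\sum_j\eta_{c_j}(x-x_j),\qquad \bar u=\sum_jU_{c_j}(x-x_j,y),$$
$$d_s(t;\mathbf c,\mathbf x)^2=\int_s^\infty\Big[(\eta-\bar\eta)^2+\int_{-1}^{\eta}\big(|u-\bar u|^2+\omega^2\big)dy\Big]dx,\qquad d=d_{-\infty}.$$

**Definition 2.** A solution defined for all $t\in\mathbb R$ is *localized* if there is a function $\xi(t)$ such that
$$\lim_{R\to\infty}\ \sup_t\int_{|x-\xi(t)|>R}\Big[\eta^2+\int_{-1}^\eta(|u|^2+\omega^2)\,dy\Big]dx=0.$$

The following theorems hold with an absolute constant $c_*>1$.

**Theorem 1.1 (Rigidity).** *Let $1<c<c_*$. There is $\delta_0>0$ with the following property. Suppose that a regular localized solution satisfies $d(0;c,0)\le\delta$ and $\sup_{t\in\mathbb R}\mathcal B(t)\le\delta^{-\alpha/8}$ for some $0<\delta\le\delta_0$. Then it is a solitary wave.*

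**Theorem 1.2 (Asymptotic stability of a solitary wave).** *Let $1<\sigma<c<c_*$. There are $\delta_0,C>0$ with the following property. Let $0<\delta\le\delta_0$ and $0<T\le\infty$, and let $(\eta,u)$ be a regular solution on $[0,T)$ with*
$$d(0;c,0)\le\delta,\qquad \sup_{0\le t<T}\mathcal B(t)\le\delta^{-\alpha/8}.$$
*Then there is a $C^1$ function $x(t)$ such that*
$$d(t;c,x(t))+|\dot x(t)-c|\le C\delta\qquad(0\le t<T).$$
*If $T=\infty$, then $\dot x(t)$ converges to some $c^\star$, and $d_{\sigma t}(t;c^\star,x(t))\to0$ as $t\to\infty$.*

**Theorem 1.3 (Asymptotic stability of well-ordered trains).** *Let $1<\sigma<c_1^0<\dots<c_N^0<c_*$. There are $\delta_0,C,K>0$ with the following property. Let $0<\delta\le\delta_0$ and $0<T\le\infty$, and let $(\eta,u)$ be a regular solution on $[0,T)$ with*
$$d(0;\mathbf c^0,\mathbf x^0)\le\delta,\qquad x^0_{j+1}-x^0_j\ge K|\log\delta|,\qquad \sup_{0\le t<T}\mathcal B(t)\le\delta^{-\alpha/8}.\tag{1.2}$$
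*Then there is a $C^1$ function $\mathbf x(t)$ such that*
$$d(t;\mathbf c^0,\mathbf x(t))+|\dot{\mathbf x}(t)-\mathbf c^0|\le C\delta\qquad(0\le t<T).\tag{1.3}$$
*If $T=\infty$, then $\dot{\mathbf x}(t)$ converges to some $\mathbf c^\star$, and*
$$\lim_{t\to\infty}d_{\sigma t}(t;\mathbf c^\star,\mathbf x(t))=0.\tag{1.4}$$

We do not prove that the bound on $\mathcal B$ persists for all time. What the theorems show is that loss of regularity is the only possible mechanism of instability: a regular solution cannot leave the $C\delta$-neighbourhood of the train before $\mathcal B$ has grown past $\delta^{-\alpha/8}$. The constants do not depend on $T$. The exponent $\alpha$ may be arbitrarily small, and the limiting space $C^{0,1}\times C^{0,1/2}$ is the scale-invariant one, which measures the corner of the Stokes wave of greatest height.

### 1.4. Challenges and methodology

The idea of controlling the perturbation by a weighted linear estimate together with a virial inequality, with no Lyapunov functional, is Mizumachi's [18, 19]. His argument subtracts a small global solution of the nonlinear equation, and it treats the nonlinearity as a bounded perturbation. Neither step is available for (1.1). We proceed in three steps.

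First, we use a relative energy in the sense of Dafermos [9]; a related functional for free boundary flows appears in [13]. It satisfies an exact local balance law with no loss of derivatives. A Green identity for the pressure shows that, away from the solitary waves, this energy travels at speed at most $1+o(1)$. This gives a monotonicity formula of the type introduced in [15]. A different local energy estimate, for small water waves, is proved in [1].

Second, the same formula bounds the energy near a solitary wave by a *negative* Sobolev norm of the perturbation. We estimate that norm by the theorem of Pego and Sun, after applying the resolvent of the linearized operator. The derivative lost in the nonlinearity is then harmless.

Third, to enter the weighted space we cut the perturbation off at distance $L$ ahead of the wave. The cutoff costs a factor $e^{aL}$. The monotonicity formula, with a steeper weight, gains $e^{-2aL}$. This replaces the subtraction of a global solution.

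### 1.5. Organization of the paper

Section 2 recalls the two results we take from [21] and sets up the modulation theory. Section 3 proves the monotonicity formula, and Section 4 the decay of the perturbation near each wave. Sections 5 and 6 contain the proofs of the theorems.

## 2. Preliminaries

The letter $C_0$ denotes absolute constants. The symbols $C$, $\lesssim$ and $O(\cdot)$ may depend on $\alpha$, $\sigma$ and the speeds $\mathbf c^0$. They never depend on $\delta$, on time, or on the parameters $M$ and $L$ below. Integrals over a graph are taken with respect to $dx$. With $w^\perp=(-w_2,w_1)$,
$$w\cdot\nabla w=\tfrac12\nabla|w|^2+(\operatorname{curl}w)\,w^\perp.\tag{2.1}$$

### 2.1. Solitary waves and the linearized operator

**Proposition 2.1** ([2], [21, Appendix]). *For small $\epsilon$ there is an irrotational solitary wave with $\eta_c$ even. Its domain $\Omega_c$ is the image of $\mathbb R\times(-1,0)$ under a conformal map $\mathcal Z_c$ that preserves the bottom, and $(U_{c,1}-iU_{c,2})\circ\mathcal Z_c=c(1-1/\mathcal Z_c')$. The function $\mathsf x_c=\operatorname{Re}\mathcal Z_c|_{\mathbb R}$ satisfies*
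$$\mathsf x_c'(\xi)=1+\epsilon^2\Theta_\epsilon(\epsilon\xi),$$
*where $\epsilon\mapsto\cosh(\frac32\,\cdot)\,\Theta_\epsilon$ is a bounded smooth map into $H^{20}(\mathbb R)$.*

Inside the strip, $\mathcal Z_c'-1$ is obtained from $\epsilon^2\Theta_\epsilon(\epsilon\,\cdot)$ by Fourier multipliers that are analytic near the real axis. It follows that, for $-1\le y\le1$,
$$|\eta_c|+|U_c|\le C_0\epsilon^2e^{-\frac54\epsilon|x|},\qquad |\eta_c'|+|\eta_c''|+|\nabla U_c|+|\nabla^2U_c|\le C_0\epsilon^3e^{-\frac54\epsilon|x|}.\tag{2.2}$$
Moreover, the derivatives of $\eta_c$ and $\psi_c$ of order at most six in $(c,x,y)$ are $O(e^{-\frac54\epsilon|x|})$, locally uniformly in $c$. Set
$$B_c=cU_{c,1},\qquad p_c=B_c-\tfrac12|U_c|^2-y,\qquad\omega_c=\operatorname{curl}U_c .$$
Then
$$-c\,\partial_xU_c+\nabla B_c=-c\,\omega_c\mathbf e_2,\qquad |\omega_c|\lesssim(y-\eta_c)_+^2\,e^{-\frac54\epsilon|x|}.\tag{2.3}$$
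On the surface $\Gamma_c$ we have
$$\psi_c=c\eta_c,\quad p_c=0,\quad (U_c-c\mathbf e_1)\cdot\nabla p_c=0,\quad \partial_xp_c+(U_c-c\mathbf e_1)\cdot\nabla U_{c,1}=0.\tag{2.4}$$
Let $H(c)=\frac12\int\eta_c^2+\frac12\int_{\Omega_c}|U_c|^2$. Since $p_c=0$ on $\Gamma_c$,
$$\int_{\Omega_c}U_c\cdot\partial U_c+\int_{\Gamma_c}B_c\,\partial\eta_c=\begin{cases}H'(c),&\partial=\partial_c,\\0,&\partial=\partial_x.\end{cases}\tag{2.5}$$

Define $\mathcal H\theta=\psi|_{\Gamma_c}$, where $\psi$ is harmonic in $\Omega_c$, vanishes on the bottom, and satisfies $\nabla\psi\cdot(-\eta_c',1)=\theta$ on $\Gamma_c$. The operator $\mathcal H$ is symmetric, and
$$(\mathcal H\theta)\circ\mathsf x_c=\frac{\tanh D}{D}\big(\mathsf x_c'\;\theta\circ\mathsf x_c\big),\qquad D=-i\partial_\xi .$$
Hence, for $-1\le s\le0$ and $|b|\le1$,
$$\|w\,\mathcal H\theta\|_{H^{s+1}}\lesssim\|w\theta\|_{H^s},\qquad w=e^{bx}\ \text{ or }\ w=\operatorname{sech}(b(x-L)).\tag{2.6}$$
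The second case follows from the first by splitting $\theta$ smoothly at $x=L$.

Let $V=U_{c,1}|_{\Gamma_c}$ and $\mathfrak a=-\partial_yp_c|_{\Gamma_c}$. In the moving frame, the irrotational linearization of (1.1) is $Z_t=AZ$, where
$$Z=\begin{pmatrix}\zeta\\\theta\end{pmatrix},\qquad A=\partial_x\mathcal M,\qquad\mathcal M=\begin{pmatrix}c-V&-\mathcal H\\-\mathfrak a&c-V\end{pmatrix}.$$
Here $\theta$ is the $x$-derivative of the surface value of the perturbation of the potential, that is, of the usual good unknown [14]. Differentiating the family of waves gives $Az_1=0$ and $Az_2=-z_1$, where
$$z_1=(\eta_c',V'),\qquad z_2=\big(\partial_c\eta_c,\ (1,\eta_c')\cdot\partial_cU_c|_{\Gamma_c}\big).$$
Put $\|f\|_{H^s_a}=\|e^{ax}f\|_{H^s}$, $\mathcal X=H^0_a\times H_a^{-1/2}$ and $\mathcal X^1=H^1_a\times H_a^{1/2}$.

**Proposition 2.2** (Pego–Sun [21]). *Fix $0<\hat a\le\frac12$, and let $a=\hat a\epsilon$ with $\epsilon$ sufficiently small. Then $A$ generates a strongly continuous semigroup on $\mathcal X$, and its domain contains $\mathcal X^1$. Zero is an isolated eigenvalue whose spectral projection $\Pi$ has range $\operatorname{span}\{z_1,z_2\}$. There are $K_0,\beta_0>0$, depending on $\epsilon$ and $\hat a$, such that*
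$$\|e^{tA}(1-\Pi)\|\le K_0e^{-\beta_0t}\qquad(t\ge0).$$

In [21] this is written in slightly different units and in terms of the potential. The two forms are equivalent because $\partial_x:H_a^{1/2}\to H_a^{-1/2}$ is an isomorphism. We shall take $\hat a\le\frac16$ to be a small absolute constant, and then $c_*$ close to $1$. The constants $C_0$ do not depend on $\hat a$.

**Lemma 2.3.** *Let $\ell(Z)=\int(V\zeta+\eta_c\theta)$ and $\ell'(Z)=\int\eta_c'\zeta$. Then $H'(c)\ne0$, and*
$$\|Y\|_{\mathcal X}\lesssim\|(1-\Pi)Y\|_{\mathcal X}+|\ell((1-A)Y)|+|\ell'((1-A)Y)|\qquad(Y\in\operatorname{dom}A),\tag{2.7}$$
$$\|(1-A)^{-1}\partial_xF\|_{\mathcal X}\lesssim\|F\|_{\mathcal X}\qquad(F\in\mathcal X^1).\tag{2.8}$$

*Proof.* From $\mathcal Mz_1=0$ and the symmetry of $\mathcal H$ we get $\ell A=0$. Thus $\ell=\ell e^{tA}$, and letting $t\to\infty$ gives $\ell=\ell\Pi$. Since $\ell(z_1)=-\ell(Az_2)=0$ and $\ell\neq0$, we have $\ell(z_2)\ne0$. By (2.5), Green's formula and $\psi_c=c\eta_c$ on $\Gamma_c$, we have $H'(c)=c\,\ell(z_2)\ne0$.

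As $\ell'(z_1)\neq0$, the pair $(\ell,\ell')$ is injective on the range of $\Pi$, where $1-A$ is invertible. Both $\ell(1-A)$ and $\ell'(1-A)$ extend boundedly to $\mathcal X$. This proves (2.7).

Write $\mathcal M=(1+J)(c-V)$, where
$$J(\zeta,\theta)=-\Big(\mathcal H\frac{\theta}{c-V},\ \frac{\mathfrak a\zeta}{c-V}\Big).$$
By (2.6), $J$ is bounded on $\mathcal X$ and on $\mathcal X^1$, and $J^2$ maps $\mathcal X$ to $\mathcal X^1$. With $S=(c-V)^{-1}(1-J)$ we have $\mathcal MS=1-J^2$, so $\partial_xF=ASF+\partial_xJ^2F$. Since $(1-A)^{-1}A$ is bounded, (2.8) follows. ∎

### 2.2. Modulation theory

From now on $(\eta,u)$ satisfies (1.2). Let $\epsilon_j$ correspond to $c_j^0$, and put $a_j=\hat a\epsilon_j$ and $K=8/a_1$. For $\mathbf c$ near $\mathbf c^0$, a subscript $j$ denotes the wave of speed $c_j$ centred at $x_j$. Set
$$\zeta=\eta-\bar\eta,\qquad v=u-\bar u,\qquad \int_\Sigma=\int_{\mathbb R}\int_{\bar\eta}^{\eta}dy\,dx,$$
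$$E_j=\operatorname{sech}(\epsilon_j(x-x_j)),\qquad W_j=\operatorname{sech}(a_j(x-x_j)),\qquad\beta=\sum_j\epsilon_j^2E_j,$$
$$I=\sum_{j\ne k}E_jE_k,\qquad \iota=\exp\Big(-\frac{a_1}2\min_j(x_{j+1}-x_j)\Big).$$
If $N=1$, then $I=\iota=0$. The functions $I$ and $W_jE_k$, $k\neq j$, are $O(\iota)$ in $L^1\cap L^\infty$. Also $E_j\le2W_j^2$ and $E_j\lesssim W_j^6$.

We impose the orthogonality conditions
$$\int_\Omega U_j\cdot v+\int_\Sigma B_j=0,\qquad\int\zeta\,\partial_x\eta_j=0\qquad(1\le j\le N).\tag{2.9}$$
The left sides are $O(d)$ and have bounded second derivatives in $(\mathbf c,\mathbf x)$. By (2.5) and parity, their Jacobian is diagonal up to $O(d+\iota)$, with entries $-H'(c_j)$ and $\|\eta_{c_j}'\|_2^2$.

The implicit function theorem therefore gives a solution of (2.9) at $t=0$ within $O(\delta)$ of $(\mathbf c^0,\mathbf x^0)$. It continues as a $C^1$ function of $t$ while $d$, $\iota$ and $|\mathbf c-\mathbf c^0|$ remain small. Given a large $M$, let $[0,T^*)\subset[0,T)$ be the maximal interval on which
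$$d(t;\mathbf c(t),\mathbf x(t))+|\mathbf c(t)-\mathbf c^0|\le M\delta,\qquad\iota\le\delta^2.\tag{2.10}$$
Until Section 5 we work on this interval, with $\delta$ small in terms of $M$. We put $\nu=\delta^{\alpha/10}\ge M\delta$.

**Lemma 2.4.** *On $[0,T^*)$,*
$$\|\zeta\|_{C^{1,\alpha/2}}+\|v\|_{L^\infty}\le\nu,\qquad|v(x,\eta)|^4\le\nu^2\int_{-1}^\eta|v|^2dy.\tag{2.11}$$

*Proof.* Let $R=\delta^{-\alpha/8}$. Interpolation between $L^2$ and $C^{1,\alpha}$ gives $\|\zeta\|_{C^{1,\alpha/2}}\lesssim(M\delta)^{\alpha/4}R$. Thus $\Omega$ is uniformly Lipschitz, and interpolation between $L^2$ and $C^{1/2}$ gives $\|v\|_\infty\lesssim(M\delta)^{1/3}R$.

Let $s=|v(x,\eta)|$. Then $|v|\ge s/2$ on a vertical segment of length $\gtrsim(s/R)^{2/(1+2\alpha)}$. Hence $s^4\lesssim s^{2\alpha}R^2\int|v|^2dy$. Finally, $s^{2\alpha}R^2\lesssim M\delta^{7\alpha/24}$, which is much smaller than $\nu^2$. ∎

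This is the only place where the bound on $\mathcal B$ is used.

### 2.3. Equations for the perturbation

Write
$$\mathcal P_j=\dot c_j\partial_c-(\dot x_j-c_j)\partial_x,\qquad m_j=|\dot c_j|+|\dot x_j-c_j|,\qquad m=\sum_jm_j.$$
The time derivative of any quantity attached to the $j$th wave is then given by $-c_j\partial_x+\mathcal P_j$. Define
$$\bar p=-y+\sum_j(p_j+y)-r(t,x),$$
with $r$ chosen so that $\bar p=0$ on $\bar\Gamma=\{y=\bar\eta\}$. By (2.4), $r$ and $r_x$ are $O(I)$, and $r_t=O((1+m)I)$. Put
$$\bar\omega=\operatorname{curl}\bar u,\qquad\bar f=\bar u_t+\nabla(\bar p+y+\tfrac12|\bar u|^2),\qquad q=p-\bar p+\tfrac12|v|^2 .$$
By (2.3), in $\Omega$ we have
$$|\bar\omega|+\Big|\bar f-\sum_j\mathcal P_jU_j\Big|\lesssim\sum_jE_j\zeta^2+I.\tag{2.12}$$
Using (2.1) and its polarized form, we obtain two versions of the equation for $v$:
$$v_t+\nabla(q+\bar u\cdot v)=-\bar f-\omega u^\perp,\tag{2.13}$$
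$$v_t+\bar u\cdot\nabla v+v\cdot\nabla\bar u+\nabla q=-f-\omega v^\perp,\qquad f=\bar f+\bar\omega(\bar u-v)^\perp.\tag{2.14}$$

Next, let
$$\boldsymbol\tau=(1,\eta_x),\qquad\theta=v\cdot\boldsymbol\tau|_\Gamma,\qquad\mu=\int_{-1}^\eta v_1\,dy .$$
The kinematic condition reads $\eta_t+\partial_x\int_{-1}^\eta u_1dy=0$. Since $\psi_j=c_j\eta_j$ on $y=\eta_j$, it becomes
$$\zeta_t+\partial_x\Big(\mu+\int_{\bar\eta}^\eta\bar u_1dy+r_1\Big)=-\sum_j\mathcal P_j\eta_j,\qquad|r_1|+|\partial_xr_1|\lesssim I.\tag{2.15}$$
The chain rule gives $\theta_t=\boldsymbol\tau\cdot v_t+\partial_x(\eta_tv_2|_\Gamma)-\eta_t\operatorname{curl}v$. Insert (2.13), and use $\boldsymbol\tau\cdot u^\perp=-\eta_t=-(\bar u+v)\cdot\mathbf n$. With all functions evaluated on $\Gamma$, we find
$$\theta_t+\partial_x(\bar u_1\theta-\bar p+Q)=\eta_t\bar\omega-\boldsymbol\tau\cdot\bar f,\qquad Q=\tfrac12(v_1^2-v_2^2)+\eta_xv_1v_2.\tag{2.16}$$

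The *relative energy density* is
$$e=\frac12\int_{-1}^\eta|v|^2dy-\int_{\bar\eta}^\eta\bar p\,dy.$$
Since $|\partial_y\bar p+1|\le C_0\beta$,
$$\Big|e-\frac12\zeta^2-\frac12\int_{-1}^\eta|v|^2dy\Big|\le C_0\beta e.\tag{2.17}$$
We measure the perturbation near the $j$th wave by
$$\mathcal N_j=\Big(\int W_j^2e\,dx\Big)^{1/2},\qquad\mathcal K_j=\|W_j^2\zeta\|_{H^{-1}}+\|W_j^2\mu\|_{L^2}\lesssim\mathcal N_j\lesssim\nu .$$

### 2.4. Evolution of the parameters

**Lemma 2.5.** *We have*
$$|\dot c_j|\lesssim\mathcal N_j^2+\iota,\qquad m_j\lesssim\mathcal K_j+\nu\mathcal N_j+\iota\lesssim\mathcal N_j+\iota.\tag{2.18}$$

*Proof.* Let $\mathcal R$ denote any term that is $O(\mathcal N_j^2+m_j\mathcal N_j+(1+m)\iota)$. We differentiate the first condition in (2.9).

By (2.3), $\partial_tU_j=-\nabla B_j-c_j\omega_j\mathbf e_2+\mathcal P_jU_j$. Using (2.12) and (2.13), we get
$$\frac d{dt}\int_\Omega U_j\cdot v=\int_\Gamma(\bar p\,U_j-B_jv)\cdot\mathbf n-\int_\Omega U_j\cdot\mathcal P_jU_j+\mathcal Q+\mathcal R,$$
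$$\mathcal Q=\int_\Gamma\big[(U_j\cdot v)v-\tfrac12|v|^2U_j\big]\cdot\mathbf n-\int_\Omega\omega\,U_j\cdot v^\perp .$$
Here we used that $(U_j\cdot v)\,\bar u\cdot\mathbf n-(\bar u\cdot v)\,U_j\cdot\mathbf n$ and $U_j\cdot\bar u^\perp$ are $O(I)$. By the divergence theorem and (2.1),
$$\mathcal Q=\int_\Omega\big[v\cdot(v\cdot\nabla U_j)-\bar\omega\,U_j\cdot v^\perp\big]=\mathcal R.$$
Also,
$$\frac d{dt}\int_\Sigma B_j=\int_\Gamma B_j(\bar u+v)\cdot\mathbf n-\int_{\bar\Gamma}B_j\bar\eta_t-c_j\int_\Sigma\partial_xB_j+\mathcal R.$$

Add the two identities, and apply the divergence theorem to $\bar pU_j+B_j\bar u$ between $\bar\Gamma$ and $\Gamma$. On $\bar\Gamma$ we have $\bar p=0$ and $\bar u\cdot(-\bar\eta_x,1)-\bar\eta_t=-\sum_k\mathcal P_k\eta_k+O(I)$. Hence
$$0=-\int_\Omega U_j\cdot\mathcal P_jU_j-\int_{\bar\Gamma}B_j\,\mathcal P_j\eta_j+\int_\Sigma\big[U_j\cdot\nabla p_j+(U_j-c_j\mathbf e_1)\cdot\nabla B_j\big]+\mathcal R.$$
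The last integrand vanishes on $y=\eta_j$ by (2.4), so its integral is of type $\mathcal R$. Now (2.5) gives $H'(c_j)\dot c_j=\mathcal R$.

Differentiating the second condition in (2.9) and using (2.15), we obtain
$$\|\eta_{c_j}'\|_2^2\,(\dot x_j-c_j)=-\int\big[\mu+(V_j-c_j)\zeta\big]\partial_x^2\eta_j+\mathcal R=O(\mathcal K_j)+\mathcal R.$$
Summing over $j$ gives $m\lesssim\nu$, and (2.18) follows. ∎

In particular, $|\dot x_j-c_j^0|\lesssim\nu$. Thus $\dot x_j\ge1+\epsilon_j^2/4$, the waves separate linearly, and
$$\int_0^{T^*}\iota\,dt\lesssim\delta^2.\tag{2.19}$$

## 3. Monotonicity formula

### 3.1. The local balance law

**Lemma 3.1.** *We have $e_t+\partial_x\mathsf F=\mathsf S$, where*
$$\mathsf F=\int_{-1}^\eta\big(qv_1+\tfrac12\bar u_1|v|^2\big)dy-\int_{\bar\eta}^\eta\bar u_1\bar p\,dy,$$
$$|\mathsf S|\le C_0\sum_k\epsilon_k^3E_k\,e+C\Big(\sum_km_kE_k+I\Big)\sqrt e.\tag{3.1}$$

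*Proof.* Multiply (2.14) by $v$ and integrate in $y$. The term $\omega v^\perp$ drops out. Since $\eta_t=(\bar u+v)\cdot\mathbf n$ and $q=-\bar p+\frac12|v|^2$ on $\Gamma$,
$$\partial_t\int_{-1}^\eta\frac{|v|^2}2dy+\partial_x\int_{-1}^\eta\Big(qv_1+\bar u_1\frac{|v|^2}2\Big)dy=\bar p\,v\cdot\mathbf n|_\Gamma-\int_{-1}^\eta v\cdot(v\cdot\nabla\bar u+f)\,dy.$$
Since $\bar p=0$ on $\bar\Gamma$ and $\operatorname{div}\bar u=0$,
$$\partial_t\int_{\bar\eta}^\eta\bar p\,dy+\partial_x\int_{\bar\eta}^\eta\bar u_1\bar p\,dy=\bar p\,v\cdot\mathbf n|_\Gamma+\int_{\bar\eta}^\eta(\bar p_t+\bar u\cdot\nabla\bar p)\,dy.$$
On subtracting, the boundary terms cancel.

The terms with $v$ are bounded by (2.2), (2.11) and (2.12). Finally,
$$\bar p_t+\bar u\cdot\nabla\bar p=\sum_k(U_k-c_k\mathbf e_1)\cdot\nabla p_k+O\Big(\sum_km_kE_k+I\Big).$$
By (2.2) and (2.4), the $k$th term of the first sum is at most $C_0\epsilon_k^3E_k|y-\eta_k|$ in absolute value. This proves (3.1). ∎

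### 3.2. The pressure

A *weight of rate $\lambda$* is a bounded positive $C^2$ function $\rho(x)$ with $|\rho'|\le\lambda\rho$ and $|\rho''|\le\lambda^2\rho$. Rates add under products. The weights $E_j$ and $\operatorname{sech}^2(bx)$ have rates $\epsilon_j$ and $2b$.

Write $q=h+q_0$, where $h\in H^1(\Omega)$ is harmonic, $h=q$ on $\Gamma$, and $h_y=0$ on the bottom. Define
$$\mathcal D_\rho=\int_\Omega\rho\,\big[(\eta-y)|\nabla h|^2+|v-h\mathbf e_1|^2\big].$$

**Lemma 3.2.** *Let $\rho$ have rate $\lambda\le\frac1{20}$, and put $\mathbf g=2v\cdot\nabla\bar u+f+\omega v^\perp$. Then*
$$\int_\Omega\rho q_0^2\le C_0\int_\Omega\rho|\mathbf g|^2,\tag{3.2}$$
$$\int_\Omega\rho h^2+\frac12\int_\Omega\rho(\eta-y)|\nabla h|^2\le\int\rho\zeta^2+\int\rho\,(C_0\lambda^2+C_0\beta+C\nu)\,e,\tag{3.3}$$
$$\int\rho e\le C_0\Big(\mathcal D_\rho+\int\rho\mu^2\Big).\tag{3.4}$$

*Proof.* We have $\operatorname{div}(\bar u\cdot\nabla v)=\operatorname{div}(v\cdot\nabla\bar u)$. Hence (2.14) gives $-\Delta q_0=\operatorname{div}\mathbf g$, with $\partial_yq_0=-\mathbf g_2$ on the bottom and $q_0=0$ on $\Gamma$. Test this equation with $\rho q_0$ and use the Poincaré inequality $\int q_0^2dy\le\int(\partial_yq_0)^2dy$. This gives (3.2).

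Let $\mathsf z$ be the bounded harmonic function in $\Omega$ with $\mathsf z_y=0$ on the bottom and
$$\mathsf z=\tfrac12(1+\eta)^2-\tfrac12(1+\bar\eta)^2\quad\text{on }\Gamma.$$
Reflect across the bottom. The maximum principle, the boundary $C^{1,\alpha/2}$ estimate [12, Section 8.11] and (2.11) give $\|\mathsf z\|_{C^1}\lesssim\nu$. Set
$$\phi=\tfrac12(1+\bar\eta)^2-\tfrac12(1+y)^2+\mathsf z .$$
Then $\phi=0$ on $\Gamma$, $\phi_y=0$ on the bottom, $\phi\le1$, and
$$\tfrac14(\eta-y)\le\phi\le2(\eta-y),\qquad |\Delta\phi+1|+|\phi_x|+\big|\nabla\phi\cdot\mathbf n|_\Gamma+1\big|\le C_0\beta+C\nu .$$
Testing $\Delta h=0$ with $\rho\phi h$ gives the Green identity
$$\int_\Omega\big(-\Delta(\rho\phi)\big)h^2+2\int_\Omega\rho\phi|\nabla h|^2=\int_\Gamma\rho\,(-\nabla\phi\cdot\mathbf n)\,h^2.\tag{3.5}$$
In it,
$$|\Delta(\rho\phi)+\rho|\le(\lambda^2+C_0\beta+C\nu)\rho,\qquad \big|h|_\Gamma-\zeta\big|\le(C_0\beta+C\nu)\sqrt e.\tag{3.6}$$
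The second bound follows from $h|_\Gamma=-\bar p+\frac12|v|^2$ and (2.11).

For any weight of rate at most $\frac1{10}$, (3.5) and (3.6) first give $\int_\Omega\rho h^2\le C_0\int\rho e$. Apply this to $\rho$ and to each $\rho E_k$ in order to bound the error terms on the left of (3.5). This yields (3.3).

Read in the other direction, (3.5) gives
$$\int_\Gamma\rho h^2\le C_0\int_\Omega\rho\,\big(h^2+(\eta-y)|\nabla h|^2\big).$$
For fixed $x$, the Cauchy–Schwarz inequality gives
$$|h(y)-h(y')|^2\le\Big|\log\frac{\eta-y}{\eta-y'}\Big|\int_{-1}^\eta(\eta-s)h_s^2\,ds.$$
Since $\int h\,dy=\mu+\int(h-v_1)\,dy$, it follows that
$$\int_{-1}^\eta h^2dy\le C_0\Big(\mu^2+\int_{-1}^\eta\big[(\eta-y)h_y^2+(v_1-h)^2\big]dy\Big).$$
Finally, (2.17) and (3.6) give $e\le C_0\big(h^2|_\Gamma+\int(h^2+|v-h\mathbf e_1|^2)\,dy\big)$. These bounds prove (3.4). ∎

### 3.3. Almost monotonicity

**Proposition 3.3.** *There is an absolute constant $C_1$ with the following property. Let $\sigma'>1$, $\gamma=\frac14\min(\sigma'-1,1)$ and $0<b\le(\gamma/C_1)^{1/2}$. Let $X(t)$ be $C^1$ with $\dot X\ge\sigma'$, and put*
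$$\Psi=\tfrac12\big(1+\tanh(b(x-X))\big),\qquad\rho=\operatorname{sech}^2(b(x-X)),\qquad\mathcal E_\Psi=\int\Psi e+\int_\Omega\Psi\omega^2 .$$
*If $\delta$ is small enough, then*
$$\dot{\mathcal E}_\Psi+\frac b8\mathcal D_\rho+b\gamma\int\rho e\le\sum_k\int\Psi E_k\big[C_0\Lambda_ke+C(m_k\sqrt e+m_k^2)\big]dx+C\iota,\tag{3.7}$$
*where $\Lambda_k=\epsilon_k^3+b\epsilon_k^2+b\gamma^{-1}\epsilon_k^6$. Here $C$ and the smallness of $\delta$ may depend on $\sigma'$ and $b$, but not on $X$.*

*Proof.* By (2.17) and (3.3) with $\lambda=2b$,
$$\begin{aligned}\int\rho e-\int_\Omega\rho hv_1&\ge\frac12\Big(\int\rho\zeta^2-\int_\Omega\rho h^2\Big)+\frac12\int_\Omega\rho|v-h\mathbf e_1|^2-C_0\int\rho\beta e\\&\ge\frac14\mathcal D_\rho-\int\rho\,(C_0b^2+C_0\beta+C\nu)\,e.\end{aligned}$$
By (3.2),
$$\Big|\int_\Omega\rho q_0v_1\Big|\le\gamma\int\rho e+C_0\gamma^{-1}\int_\Omega\rho|\mathbf g|^2,$$
and by (2.2), (2.11) and (2.12),
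$$|\mathbf g|^2\le C_0\sum_k\epsilon_k^6E_k|v|^2+C\Big(\sum_km_k^2E_k+I^2+\nu^2\zeta^2+\nu^2\omega^2\Big).$$
The remaining terms of $\mathsf F$ are at most $C_0\beta e$.

Choose $C_1$ large and $\delta$ small, so that $2b\le\frac1{20}$ and $C_0b^2+C\nu\le\gamma$. Since $\dot X\ge1+4\gamma$,
$$\begin{aligned}\int\rho(\dot Xe-\mathsf F)\ge{}&\frac14\mathcal D_\rho+2\gamma\int\rho e-C\nu^2\int_\Omega\rho\omega^2-C\iota\\&-\sum_k\int\rho E_k\big[C_0(\epsilon_k^2+\gamma^{-1}\epsilon_k^6)e+Cm_k^2\big].\end{aligned}$$
Now $\Psi_x=\frac b2\rho$, so Lemma 3.1 gives
$$\frac d{dt}\int\Psi e=-\frac b2\int\rho(\dot Xe-\mathsf F)+\int\Psi\mathsf S .$$
Since $\omega$ is transported and $|u|\le\frac12$,
$$\frac d{dt}\int_\Omega\Psi\omega^2=\frac b2\int_\Omega\rho(u_1-\dot X)\omega^2\le-\frac b4\int_\Omega\rho\omega^2.\tag{3.8}$$
Add the two relations and use (3.1) and $\rho\le4\Psi$. ∎

By (2.18), the right side of (3.7) is always $O(\sum_k\mathcal N_k^2+\iota)$. Moreover, (2.19) and (3.8), with $X=x_j$ and $b=a_j$, give
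$$\int_0^{T^*}\mathcal V^2dt\lesssim\delta^2,\qquad\text{where }\ \mathcal V=\iota^{1/2}+\sum_j\|W_j\omega\|_{L^2(\Omega)}.\tag{3.9}$$

We now fix $\hat a\le\frac16$ so that $64C_1\hat a^2\le1$. Then Proposition 3.3 applies with $\sigma'=1+\epsilon_j^2/4$ and $b\in\{a_j,2a_j\}$.

## 4. Decay of the perturbation near the solitary waves

The aim of this section is the following estimate.

**Proposition 4.1.** *We have $\displaystyle\sum_j\int_0^{T^*}\mathcal N_j^2\,dt\lesssim\delta^2$.*

Fix $j$ and pass to the coordinate $x-x_j(t)$. Write $c=c_j^0$, $\epsilon=\epsilon_j$, $a=a_j$ and $W=\operatorname{sech}(ax)$. The objects $A,\mathcal M,\mathcal H,V,\mathfrak a,z_i,\ell,\ell'$ refer to this fixed speed $c$. Put $Z=(\zeta,\theta)$. For a pair $F$, let
$$\|F\|_W=\|WF_1\|_{L^2}+\|WF_2\|_{H^{-1/2}} .$$

### 4.1. Reduction to the linearized equation

**Lemma 4.2.** *For $w=\operatorname{sech}(b(x-L))$ with $0\le b\le1$,*
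$$\|w\theta\|_{H^{-1/2}}\lesssim\|wv\|_{L^2(\Omega)}+\|w\operatorname{curl}v\|_{L^2(\Omega)}.\tag{4.1}$$
*In particular, $\|Z\|_W\lesssim\mathcal N_j+\mathcal V$. Moreover,*
$$\|W(\mu-\mathcal H\theta)\|_{L^2}+|\ell(Z)|+|\ell'(Z)|\lesssim\nu\mathcal N_j+\mathcal V.\tag{4.2}$$

*Proof.* Let $\psi=\int_{-1}^yv_1\,dy'$, so that $v=(\psi_y,-\psi_x)$ and $\psi|_\Gamma=\mu$. For every $\Phi\in H^1(\Omega)$ vanishing on the bottom,
$$\int_\Omega\nabla\psi\cdot\nabla\Phi=\int_\Gamma\theta\,\Phi+\int_\Omega\Phi\operatorname{curl}v.\tag{4.3}$$
Taking $\Phi$ to be $w$ times an $H^1$ extension of a function in $H^{1/2}(\mathbb R)$ gives (4.1). By (2.12),
$$\|W\operatorname{curl}v\|_{L^2}\lesssim\nu\mathcal N_j+\mathcal V .$$

Pull (4.3) back to $\Omega_c$ by the map that is affine on each vertical line, and let $\tilde\psi$ be the pullback of $\psi$. The left side becomes $\int_{\Omega_c}(1+\mathsf E)\nabla\tilde\psi\cdot\nabla\Phi$, with a matrix $\mathsf E$ satisfying
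$$|\mathsf E|\lesssim|\eta-\eta_c|+|\eta_x-\eta_c'|\lesssim\nu+\sum_{k\ne j}E_k .$$
Let $\psi^0$ be the harmonic function that defines $\mathcal H\theta$. Subtract its weak formulation, take $\Phi=W^2(\tilde\psi-\psi^0)$, and use the Poincaré inequality in $y$. We obtain
$$\|W(\tilde\psi-\psi^0)\|_{H^1}\lesssim\|W\mathsf E\nabla\tilde\psi\|_{L^2}+\|W\operatorname{curl}v\|_{L^2}\lesssim\nu\mathcal N_j+\mathcal V.$$
Taking the trace bounds $\mu-\mathcal H\theta$.

Finally, use (4.3) with $\Phi=\psi_j$ in the first condition of (2.9). We have
$$\|W^{-1}(\psi_j|_\Gamma-c\eta_c)\|_{H^1}\lesssim\nu,\qquad\int_\Sigma B_j=c\int V\zeta+O(\nu\mathcal N_j).$$
This bounds $\ell(Z)$. The second condition in (2.9) gives $\ell'(Z)=O(\nu\mathcal N_j)$. ∎

**Lemma 4.3.** *We have*
$$Z_t=AZ+(\dot x_j-c_j)z_1-\dot c_jz_2+\partial_xF+G,\qquad\|F\|_W+\|G\|_W\lesssim\nu\mathcal N_j+\mathcal V.\tag{4.4}$$

*Proof.* By (2.15) and (2.16), the equation holds with
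$$F_1=(\dot x_j-c)\zeta-(\mu-\mathcal H\theta)-\Big(\int_{\bar\eta}^\eta\bar u_1dy-V\zeta\Big)-r_1,$$
$$F_2=(\dot x_j-c)\theta-(\bar u_1|_\Gamma-V)\theta+(\bar p|_\Gamma+\mathfrak a\zeta)-Q,$$
and, by (2.12), with
$$|G|\lesssim\nu m_jE_j+\nu|\zeta|+\sum_{k\ne j}E_k.$$
The bound for $G$ follows from (2.18).

We have $|\dot x_j-c|\lesssim\nu$, and $|Q|\lesssim\nu\sqrt e$ by (2.11). The last brackets in $F_1$ and $F_2$ are $O\big((\nu+\sum_{k\ne j}E_k)|\zeta|\big)$. The term $\mu-\mathcal H\theta$ is covered by (4.2).

It remains to treat $(\bar u_1|_\Gamma-V)\theta$. Functions in $W^{1,\infty}$ are multipliers on $H^{-1/2}$. The function $U_{j,1}|_\Gamma-V$ is $O(\nu)$ in $W^{1,\infty}$. For $k\ne j$, the function $WU_{k,1}|_\Gamma$ is $O(\iota)$ in $W^{1,\infty}$, while $\|\theta\|_{H^{-1/2}}\lesssim1$ by (4.1). This completes the estimate. ∎

### 4.2. Proof of Proposition 4.1

Fix $t<T^*$, and write $\|\cdot\|_t$ for the norm of $L^2(0,t)$. We argue by downward induction on $j$, so we may assume that $\|\mathcal N_k\|_t\lesssim\delta$ for $k>j$.

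We apply (3.7) with $\sigma'=1+\epsilon^2/4$ and with centres $X\ge x_j$. The terms with $k>j$ then have time integral $O(\delta^2)$, by (2.18) and the induction hypothesis. So do the terms with $k<j$, because for those $\|\Psi E_k\|_{L^1\cap L^\infty}\lesssim\iota$. Also $\mathcal E_\Psi(0)\lesssim\delta^2$. Only the term $k=j$ needs attention.

For $L\ge1$ put
$$W_L=\operatorname{sech}(2a(x-L)),\qquad\mathcal N_{j,L}^2=\int W_L^2\,e,\qquad\mathcal W=\|W^2\zeta\|_{H^{-1}}+\|W^2\theta\|_{H^{-3/2}} .$$

**Step 1: the energy ahead of the wave.** Take $X=x_j+L$ and $b=2a$. Since $\epsilon\ge6a$,
$$\Psi E_j\le e^{4a(x-L)}E_j\lesssim e^{-4aL}W^2.$$
By (2.18), the term $k=j$ in (3.7) is $O(e^{-4aL}\mathcal N_j^2+\iota)$. Hence
$$\|\mathcal N_{j,L}\|_t\lesssim\delta+e^{-2aL}\|\mathcal N_j\|_t.\tag{4.5}$$

**Step 2: reduction to a weak norm.** Take $X=x_j$ and $b=a$, so that $\rho=W^2$ and $\Lambda_j\le3\epsilon^3$. Apply (3.4) with the weight $E_j$. Since $E_j\le2W^2$ and $E_j\lesssim W^4$,
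$$C_0\Lambda_j\int E_je\le C_0\epsilon^3\,\mathcal D_{W^2}+C\mathcal K_j^2 .$$
We fix $c_*$ so close to $1$ that $C_0\epsilon^3\le a/8$. The first term is then absorbed by the left side of (3.7).

The other terms with $k=j$ are $O(m_j\mathcal N_j+m_j^2)$. By the first bound for $m_j$ in (2.18) and Young's inequality,
$$\|\mathcal N_j\|_t\lesssim\delta+\|\mathcal K_j\|_t .$$
By (2.6) and interpolation,
$$\|W^2\mathcal H\theta\|_{L^2}\lesssim\|W^2\theta\|_{H^{-1}}\lesssim\mathcal W^{1/2}\|Z\|_W^{1/2}.$$
Lemma 4.2 therefore gives
$$\mathcal K_j\lesssim\mathcal W+\mathcal W^{1/2}(\mathcal N_j+\mathcal V)^{1/2}+\nu\mathcal N_j+\mathcal V .$$
Using Young's inequality again, together with (3.9), we conclude that
$$\|\mathcal N_j\|_t\lesssim\delta+\|\mathcal W\|_t.\tag{4.6}$$

**Step 3: the weak norm.** Let $\chi(x)=\chi_0(x-L)$, where $\chi_0$ is smooth, equal to $1$ for $x\le0$ and to $0$ for $x\ge1$. Then $\chi Z$ is $C^1$ in time with values in $\mathcal X^1$, and by (4.4),
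$$(\chi Z)_t=A(\chi Z)+(\dot x_j-c_j)z_1-\dot c_jz_2+\partial_x\tilde F+\tilde G,$$
where
$$\tilde F=\chi F-[\mathcal M,\chi]Z,$$
$$\tilde G=\chi G-\chi'F-\chi'\mathcal MZ+(\chi-1)\big((\dot x_j-c_j)z_1-\dot c_jz_2\big).$$
We write $C_L$ for constants that depend on $L$.

The terms containing $F$ or $G$ are bounded in $\mathcal X$ by $C_L(\nu\mathcal N_j+\mathcal V)$. The last term of $\tilde G$ is $O(e^{-aL}m_j)$ in $\mathcal X$.

The only nonzero entry of $[\mathcal M,\chi]$ is, up to sign,
$$[\mathcal H,\chi]=(1-\chi)\mathcal H\chi-\chi\mathcal H(1-\chi).$$
On the support of $1-\chi$ we have $e^{ax}\le e^{aL}e^{2a(x-L)}$. On the support of $\chi$ we have $e^{ax}\lesssim e^{aL}e^{-2a(x-L)}$. Apply (2.6) with $w=e^{\pm2ax}$ to the two terms, and with $w=W_L$ to $\chi'\mathcal MZ$. This gives
$$\|[\mathcal M,\chi]Z\|_{\mathcal X}+\|\chi'\mathcal MZ\|_{\mathcal X}\lesssim e^{aL}\big(\|W_L\zeta\|_{L^2}+\|W_L\theta\|_{H^{-1/2}}\big).$$
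By (4.1) and (2.12), the right side is $O(e^{aL}\mathcal N_{j,L}+C_L\mathcal V)$. Altogether,
$$\|\tilde F\|_{\mathcal X}+\|\tilde G\|_{\mathcal X}\lesssim\mathcal G:=e^{aL}\mathcal N_{j,L}+(e^{-aL}+C_L\nu)\mathcal N_j+C_L\mathcal V .$$

Now put $Y=(1-A)^{-1}(\chi Z)$. The projection $1-\Pi$ removes $z_1$ and $z_2$, so
$$\partial_t(1-\Pi)Y=A(1-\Pi)Y+(1-\Pi)(1-A)^{-1}(\partial_x\tilde F+\tilde G).$$
The functions $\tilde F(t)$ belong to $\mathcal X^1$, so by (2.8) the source is $O(\mathcal G)$ in $\mathcal X$. Also $\|Y(0)\|_{\mathcal X}\le C_L\delta$ by (4.1). Proposition 2.2, Duhamel's formula and Young's convolution inequality give
$$\big\|\,\|(1-\Pi)Y\|_{\mathcal X}\big\|_t\lesssim C_L\delta+\|\mathcal G\|_t .$$

The functionals $\ell$ and $\ell'$ applied to $(1-\chi)Z$ are $O(e^{-aL}\|Z\|_W)$. With (4.2), this gives $|\ell(\chi Z)|+|\ell'(\chi Z)|\lesssim\mathcal G$. By (2.7), the last estimate therefore holds with $Y$ in place of $(1-\Pi)Y$.

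Finally, $\chi Z=Y-\partial_x\mathcal MY$, and $\mathcal M$ is bounded on $\mathcal X$. Hence
$$\|\chi\zeta\|_{H_a^{-1}}+\|\chi\theta\|_{H_a^{-3/2}}\lesssim\|Y\|_{\mathcal X},\qquad\mathcal W\lesssim\|Y\|_{\mathcal X}+e^{-aL}\|Z\|_W .$$
Using (3.9), we arrive at
$$\|\mathcal W\|_t\lesssim C_L\delta+e^{aL}\|\mathcal N_{j,L}\|_t+(e^{-aL}+C_L\nu)\|\mathcal N_j\|_t.\tag{4.7}$$

**Conclusion.** Combining (4.5), (4.6) and (4.7),
$$\|\mathcal N_j\|_t\le C_L\delta+C(e^{-aL}+C_L\nu)\|\mathcal N_j\|_t ,$$
where $C$ does not depend on $L$. Fix $L$ large, and then take $\delta$ small. The last term is absorbed, and $\|\mathcal N_j\|_t\lesssim\delta$ uniformly in $t<T^*$. This completes the induction. ∎

## 5. Orbital stability of trains of solitary waves

Integrate the balance law of Lemma 3.1 over $\mathbb R$ and use (2.18). We obtain
$$\Big|\frac d{dt}\int e\Big|+|\dot{\mathbf c}|\lesssim\sum_k\mathcal N_k^2+\iota .$$
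By Proposition 4.1 and (2.19), the right side has integral $O(\delta^2)$ over $[0,T^*)$. The norm $\|\omega\|_{L^2}$ is conserved. Hence, on $[0,T^*)$,
$$d(t;\mathbf c(t),\mathbf x(t))+|\mathbf c(t)-\mathbf c^0|\le C\delta,\qquad\int_0^{T^*}|\dot{\mathbf c}|\,dt\le C\delta^2,\tag{5.1}$$
with $C$ independent of $M$. Since the waves separate, $\iota(t)\le\iota(0)\lesssim\delta^4$.

Choose $M>2C$, and then $\delta_0$ small. Both inequalities in (2.10) are strictly improved. If $T^*<T$, the implicit function theorem would continue the parameters past $T^*$ with (2.10) still valid. Therefore $T^*=T$.

Now (1.3) follows from (5.1) and (2.18), because $d$ is Lipschitz in $\mathbf c$.

## 6. Asymptotic stability and the Liouville property

### 6.1. Convergence on $x>\sigma t$

*End of the proof of Theorem 1.3.* Let $T=\infty$. By (5.1), $\mathbf c(t)$ converges to some $\mathbf c^\star$.

Put $\sigma'=\frac12(1+\sigma)$, and fix $b$ as in Proposition 3.3. Given $t>t_1\ge0$, apply that proposition on $[t_1,t]$ with
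$$X(s)=\sigma t-\sigma'(t-s).$$
At time $t$ we have $\Psi\ge\frac12$ on $x\ge\sigma t$. Hence
$$d_{\sigma t}(t;\mathbf c(t),\mathbf x(t))^2\lesssim\mathcal E_\Psi(t_1)+\int_{t_1}^\infty\Big(\sum_k\mathcal N_k^2+\iota\Big)ds.$$
For fixed $t_1$, the centre $X(t_1)=(\sigma-\sigma')t+\sigma't_1$ tends to $+\infty$ with $t$. Thus $\mathcal E_\Psi(t_1)\to0$ by dominated convergence. Letting $t\to\infty$ and then $t_1\to\infty$, we find that the left side tends to zero. Since $\mathbf c(t)\to\mathbf c^\star$, this is (1.4).

For small $\delta_0$ we have $x_j(t)-\sigma t\to\infty$. As $\int e$ is bounded, it follows that $\mathcal N_j(t)\to0$. By (2.18), $\dot x_j(t)\to c_j^\star$. ∎

Theorem 1.2 is the case $N=1$.

### 6.2. Proof of the Liouville property

*Proof of Theorem 1.1.* Apply Theorem 1.2 with $\sigma=\frac12(1+c)$. The solution carries a fixed positive amount of energy in $|x-x(t)|\le1$ at all times $t\ge0$. Hence $\xi(t)-x(t)$ is bounded. Localization then shows that the part of $d$ coming from $x<\sigma t$ tends to zero, so $d(t;c^\star,x(t))\to0$ as $t\to+\infty$.

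The symmetry $(t,x,u_2)\mapsto(-t,-x,-u_2)$ preserves (1.1) and the family of solitary waves. We therefore also obtain a speed $c^-\in(1,c_*)$ and points $\xi_n$ such that
$$\delta_n:=d(-n;c^-,\xi_n)+\frac1n\longrightarrow0 .$$
For large $n$ we have $\mathcal B\le\delta^{-\alpha/8}\le\delta_n^{-\alpha/8}$. Apply Theorem 1.2 at the speed $c^-$, starting from time $-n$. It gives
$$\inf_{x_0}d(t;c^-,x_0)\le C\delta_n\qquad(t\ge-n).$$
Letting $n\to\infty$, we see that the infimum is zero for every $t$. It is attained, because $d$ has a positive limit as $|x_0|\to\infty$. So at each time the solution is a translate of $(\eta_{c^-},U_{c^-})$, and the kinematic condition forces it to travel at speed $c^-$. ∎
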